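# The L² Lehmer conjecture and rigidity of the lattice of algebraic integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ring $\overline{\mathbb Z}$ of all algebraic integers is a lattice in a Hilbert space. We determine, up to a constant factor, how close a vector of degree $d$ can come to the minimal length. The underlying inequality proves the $L^p$ Lehmer conjecture for all $p\ge2$; the case $p=\infty$ is Dimitrov's Schinzel–Zassenhaus theorem. We also prove that every bounded additive endomorphism of $\overline{\mathbb Z}$ is a finite $\overline{\mathbb Z}$-linear combination of Galois automorphisms. In particular the isometry group is $\mu_\infty\rtimes\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, which answers a question of van Gent. Finally, the covering radius is $1$, and the known thresholds $2\sqrt e$ and $4$ for decompositions are both sharp.

## 1. Introduction

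For $\alpha\in\overline{\mathbb Q}$ of degree $d$, with complex conjugates $\alpha_1,\dots,\alpha_d$, put
$$q(\alpha)=\|\alpha\|^2=\frac1d\sum_i|\alpha_i|^2,\qquad N(\alpha)=\prod_i|\alpha_i|^{1/d},\qquad |\alpha|_\infty=\max_i|\alpha_i|.$$
Then $N(\alpha)\le\|\alpha\|\le|\alpha|_\infty$. A nonzero algebraic integer has $N(\alpha)\ge1$. So $\overline{\mathbb Z}$ is a discrete subgroup of a real Hilbert space, and by Kronecker's theorem its shortest nonzero vectors are the roots of unity. Van Gent [vG] studied this lattice. We treat its short vectors, its symmetries and its Voronoi cell.

### Short vectors

For $\alpha\ne0$, the $L^p$ height of Allcock and Vaaler [AV] is
$$h_p(\alpha)=\Big(\sum_v\frac{d_v}{d}\,\big|\log|\alpha|_v\big|^p\Big)^{1/p},$$
with a maximum when $p=\infty$. Here $v$ runs over the places of $\mathbb Q(\alpha)$, $d_v$ is the local degree, and $|\cdot|_v$ extends a standard absolute value of $\mathbb Q$.

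The *$L^p$ Lehmer conjecture*, formulated by Fili and Miner [FM], says that $d\,h_p(\alpha)\ge c_p>0$ unless $\alpha$ is a root of unity. For $p=1$ it is Lehmer's conjecture. For $p=\infty$ it is the Schinzel–Zassenhaus conjecture, which Dimitrov [Di] proved in the form $|\alpha|_\infty\ge2^{1/(4d)}$ for algebraic integers.

To my knowledge no case with $p<\infty$ was known. For the sum $\sum_i(\log|\alpha_i|)^2$, Dobrowolski's theorem [Do] gives a lower bound of order $d^{-1}(\log\log d/\log d)^6$. Dimitrov's theorem gives one of order $d^{-2}$.

**Theorem A.** *Let $\alpha\ne0$ be an algebraic integer of degree $d$ that is not a root of unity. Then*
$$\sum_{i=1}^d(\log|\alpha_i|)^2\ge\frac1{10d}\qquad\text{and}\qquad q(\alpha)>1+\frac1{8d^2}.$$
*Both bounds are optimal up to the constants. The $L^p$ Lehmer conjecture holds for all $2\le p\le\infty$, with $c_p=10^{-1/2}$.*

This gives the optimal order of a uniform lower bound for the Euclidean minimum of the logarithmic unit lattice of a number field. It also has consequences for the Mahler measure $M(\alpha)=\prod_i\max(1,|\alpha_i|)$. Let $\theta=1.3247\ldots$ be the real root of $X^3-X-1$.

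**Corollary A′.** *For $\alpha$ as in Theorem A,*
$$\log M(\alpha)\cdot\log|\alpha|_\infty\ge\frac1{20d}\qquad\text{and}\qquad|\alpha|_\infty\ge\theta^{1/d}.$$

Thus Lehmer's conjecture holds on every family with $|\alpha|_\infty\le1+O(1/d)$. The second inequality improves Dimitrov's constant $2^{1/4}=1.189\ldots$.

### Symmetries

Let $G=\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$. Van Gent asked whether $\mu_\infty\rtimes G$ is the whole isometry group of $\overline{\mathbb Z}$ [vG, Question 7.14]. We answer this by classifying all bounded endomorphisms.

**Theorem B.** *For an additive map $T:\overline{\mathbb Z}\to\overline{\mathbb Z}$ the following are equivalent.*

1. *There is a $C$ such that $\|T\alpha\|\le C\|\alpha\|$ for all $\alpha$.*
2. *There is a $C$ such that $N(T\alpha)\le C|\alpha|_\infty$ for all $\alpha$.*
3. *$T=a_1\sigma_1+\dots+a_m\sigma_m$ with $a_i\in\overline{\mathbb Z}$ and distinct $\sigma_i\in G$.*

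*In this case $\sum_i q(a_i)\le\|T\|^2$. Every distance-preserving map $\overline{\mathbb Z}\to\overline{\mathbb Z}$ has the form $\alpha\mapsto\zeta\sigma(\alpha)+\beta$, with $\zeta\in\mu_\infty$, $\sigma\in G$ and $\beta\in\overline{\mathbb Z}$.*

So $G$ is the stabilizer of a shortest vector in the isometry group of the lattice. The metric, together with the points $0$ and $1$, determines the multiplication.

### The Voronoi cell

A *decomposition* of $\alpha\in\overline{\mathbb Z}$ is a pair $(\beta,\alpha-\beta)\in\overline{\mathbb Z}^2$ with $q(\beta)+q(\alpha-\beta)\le q(\alpha)$. Equivalently,
$$q(\beta-\alpha/2)\le q(\alpha/2).$$
A nonzero $\alpha$ is *indecomposable* if this forces $\beta\in\{0,\alpha\}$. The indecomposables cut out the Voronoi cell, and determining them is the main goal of [vG]. The following results are proved there.

- If $q(\alpha)>4$, there are infinitely many decompositions (Chinburg).
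- If $q(\alpha)<2\sqrt e$, there are finitely many, and they can be computed.
- The supremum of $q$ on indecomposables lies in $[2\sqrt2,4]$.
- The covering radius lies in $[2^{-1/4},1]$.

The range $[2\sqrt e,4]$ and the two exact values were left open.

**Theorem C.**

1. *For every rational $0<r<1$ there is an indecomposable $\alpha$ with $q(\alpha)=4^r$. Hence the supremum of $q$ on indecomposables is $4$, and the covering radius is $1$.*
2. *Let $\varepsilon>0$. For every sufficiently large prime $p$ and every $k\ge1$, the number $\alpha=p^{1/k}$ is indecomposable if $q(\alpha)\le2\sqrt e-\varepsilon$. It has infinitely many decompositions if $q(\alpha)\ge2\sqrt e+\varepsilon$.*

Both extremes therefore occur at dense sets of values in $[2\sqrt e,4]$, and neither threshold can be improved. The appropriate threshold depends on the target $x\in\overline{\mathbb Q}$. It is
$$\mathrm{ess}(x)=\inf\{\lambda:\ q(\beta-x)\le\lambda\text{ for infinitely many }\beta\in\overline{\mathbb Z}\}.$$

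**Theorem D.** *There is an algorithm that, given $x\in\overline{\mathbb Q}$ and a rational $\varepsilon>0$, finds $\beta\in\overline{\mathbb Z}$ with $q(\beta-x)\le\mathrm{dist}(x,\overline{\mathbb Z})^2+\varepsilon$.*

*There is also a procedure that, given a nonzero $\alpha\in\overline{\mathbb Z}$, finds a nontrivial decomposition or proves that none exists. It halts unless $\alpha$ is indecomposable and $\mathrm{ess}(\alpha/2)=q(\alpha/2)$.*

I do not know whether this exceptional case occurs, so the decision problem of [vG] is not completely settled. The $L^p$ Lehmer conjecture for $p<2$ also remains open.

## 2. Short vectors

We use Dimitrov's auxiliary power series. He bounds the capacity of its set of cuts by Dubinin's theorem, which sees only the longest cut. We instead add a disc of radius slightly less than $1$ and charge each cut separately. The tool is subadditivity of capacity relative to a disc, familiar from Loewner theory.

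**Lemma 2.1.** *Let $b_1,\dots,b_n\in\mathbb C^\times$, $\rho>0$, and $E=\{|z|\le\rho\}\cup\bigcup_j[0,b_j]$. Then*
$$\log\mathrm{cap}\,E\le\log\rho+\frac14\sum_j\Big(\log^+\frac{|b_j|}\rho\Big)^2.$$

*Proof.* Scale so that $\rho=1$. Put $t_j=\log^+|b_j|$ and $E_j=\{|z|\le1\}\cup[0,b_j]$. After a rotation, $z+1/z$ maps the complement of $E_j$ conformally onto the complement of $[-2,2\cosh t_j]$. Hence
$$\mathrm{cap}\,E_j=\frac{2+2\cosh t_j}4=\cosh^2(t_j/2)\le e^{t_j^2/4}.$$

Let $g_j$ and $g$ be the Green functions of the complements of $E_j$ and $E$, with pole at infinity, extended continuously by zero. On $|z|\ge1$ put $u_j=\log|z|-g_j$ and $u=\log|z|-g$. Each $u_j$ is nonnegative, because $E_j$ contains the unit disc.

The function $\sum_ju_j-u$ is harmonic on $\widehat{\mathbb C}\setminus E$. Every point of $\partial E$ lies in some $E_j$, and there $u_j=\log|z|=u$. So the boundary values are nonnegative. The maximum principle, applied at infinity, gives $\log\mathrm{cap}\,E\le\sum_j\log\mathrm{cap}\,E_j$. ∎

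We need two classical facts, both of which can be found in [Di].

- **The Arnold–Smyth congruence.** For an algebraic integer $\alpha$, the polynomials $P_k=\prod_i(X-\alpha_i^k)\in\mathbb Z[X]$ satisfy $P_4\equiv P_2\pmod4$.
- **Pólya's theorem.** Let $E\subset\mathbb C$ be compact, with connected complement and capacity less than $1$. A series in $\mathbb Z[[1/X]]$ that extends holomorphically to $\widehat{\mathbb C}\setminus E$ is a rational function.

*Proof of Theorem A.* Put $\epsilon_i=\log|\alpha_i|$ and $\Phi(\alpha)=d\sum_i\epsilon_i^2$. We show that $\Phi(\alpha)\ge1/10$ by induction on $d$.

If $\alpha$ is not a unit, then $\sum_i\epsilon_i\ge\log2$. Cauchy–Schwarz gives $\Phi(\alpha)\ge(\log2)^2>1/10$.

If $\alpha^2$ has degree $d/2$, the list $(\alpha_i^2)$ contains each of its conjugates twice. Then $\Phi(\alpha^2)=\Phi(\alpha)$, and induction applies.

We may thus assume that $\sum_i\epsilon_i=0$ and that $P_2$ is irreducible. Since $|\alpha|_\infty>1$, we have $P_2\ne P_4$. So $P_4/P_2$ has simple poles and is not the square of a rational function. The congruence and the expansion $\sqrt{1+4Y}\in\mathbb Z[[Y]]$ show that
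$$\sqrt{P_4/P_2}\in\mathbb Z[[1/X]].$$

Take $E$ as in Lemma 2.1, with $\rho=e^{-1/d}$ and with the $2d$ points $\alpha_i^2,\alpha_i^4$. The domain $\widehat{\mathbb C}\setminus E$ is simply connected and contains no zero or pole of $P_4/P_2$. So the square root extends to it, and Pólya's theorem gives $\mathrm{cap}\,E\ge1$. Therefore
$$0\le-\frac1d+\frac14\sum_i\Big[\Big(2\epsilon_i+\frac1d\Big)^2+\Big(4\epsilon_i+\frac1d\Big)^2\Big]=5\sum_i\epsilon_i^2-\frac1{2d}.$$
This is the first inequality.

For the second, return to a general $\alpha$ and put $t_i=2\epsilon_i$. Since $\sum_it_i\ge0$,
$$d\,(q(\alpha)-1)\ge\sum_i(e^{t_i}-1-t_i),$$
and every term is nonnegative. If some $t_i<-1$, the sum exceeds $1/e$. Otherwise each term is at least $t_i^2/2+t_i^3/6\ge t_i^2/3$, and the sum is at least $2/(15d)$. In both cases it exceeds $1/(8d)$.

For optimality, let $\varphi$ be the golden ratio. It is a fundamental unit, so by Capelli's criterion $\alpha=\varphi^{1/k}$ has degree $d=2k$. Half of its conjugates have modulus $\varphi^{1/k}$ and half have modulus $\varphi^{-1/k}$. Hence
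$$\sum_i\epsilon_i^2=\frac{4(\log\varphi)^2}d<\frac1d,\qquad q(\alpha)=\cosh\frac{4\log\varphi}d=1+O(d^{-2}).$$

Finally let $p\ge2$. For a unit that is not a root of unity, only the archimedean places contribute to $h_p$. Their weights sum to $1$, so $h_p\ge h_2\ge10^{-1/2}/d$. A nonzero algebraic number that is not a unit has a finite place with $d_v\big|\log|\alpha|_v\big|\ge\log2$, and so $h_p\ge(\log2)/d$. ∎

*Proof of Corollary A′.* Suppose that $\alpha^{-1}$ is not conjugate to $\alpha$. Smyth's theorem [Sm] then gives $M(\alpha)\ge\theta$. Both claims follow from $|\alpha|_\infty^d\ge M(\alpha)$ and $(\log\theta)^2>1/20$.

Otherwise the $\epsilon_i$ are symmetric about $0$, and Theorem A gives
$$\log M(\alpha)\log|\alpha|_\infty\ge\sum_{\epsilon_i>0}\epsilon_i^2\ge\frac1{20d},\qquad\log|\alpha|_\infty\ge\frac1{\sqrt{10}\,d}>\frac{\log\theta}d.\qquad∎$$

## 3. Rigidity

In Theorem B the implications (3)⇒(1)⇒(2) are clear. Assume (2), and extend $T$ to a $\mathbb Q$-linear map on $\overline{\mathbb Q}$. By homogeneity, (2) holds on all of $\overline{\mathbb Q}$.

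On each number field, $T$ is a linear combination of embeddings. Boundedness limits the number of nonzero coefficients in terms of their denominators. In a suitable Kummer extension there are so few nonzero coefficients that no denominators can occur.

### 3.1. Coefficients

For a number field $K\subset\overline{\mathbb Q}$, linear independence of embeddings gives a unique expansion
$$T|_K=\sum_{\sigma:K\to\overline{\mathbb Q}}a_\sigma\sigma,\qquad a_\sigma\in\overline{\mathbb Q}.$$
Put $S_K=\{\sigma:a_\sigma\ne0\}$. If $K\subset L$, uniqueness gives
$$a_\sigma=\sum_{\tau:L\to\overline{\mathbb Q},\ \tau|_K=\sigma}a_\tau.\tag{1}$$
Let $(e_i)$ be a $\mathbb Z$-basis of $\mathcal O_K$ and $(e_i^*)$ the dual basis for the trace. Then $a_\sigma=\sum_iT(e_i)\sigma(e_i^*)$. Writing $\mathfrak d$ for the different over $\mathbb Q$, we get
$$a_\sigma\in\mathfrak d_{\sigma K}^{-1}\,\overline{\mathbb Z}.\tag{2}$$

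**Lemma 3.1.** *Let $L/\mathbb Q$ be finite, Galois and totally complex. Suppose that $Da_\sigma\in\overline{\mathbb Z}$ for all $\sigma\in S_L$, where $D$ is a positive integer. Then $|S_L|\le30C^2D^2$. If $T$ is bounded for $\|\cdot\|$, then also $\sum_{\sigma\in S_L}q(a_\sigma)\le\|T\|^2$.*

*Proof.* Assume $m=|S_L|>0$. Let $M$ be a number field containing $L$ and the $a_\sigma$. Identify $L\otimes\mathbb R$ with the space of functions $f$ on the complex embeddings $\eta$ of $L$ such that $f(\bar\eta)=\overline{f(\eta)}$. For $\omega:M\to\mathbb C$ put
$$(Tf)(\omega)=\sum_\sigma\omega(a_\sigma)f(\omega\sigma),\qquad s_\omega=\Big(\sum_\sigma|\omega(a_\sigma)|^2\Big)^{1/2}.$$
Since $L$ is dense in $L\otimes\mathbb R$, the hypothesis gives
$$\prod_\omega|(Tf)(\omega)|^{1/[M:\mathbb Q]}\le C\max_\eta|f(\eta)|.\tag{3}$$

Choose $f$ at random. For one $\eta$ in each conjugate pair, let the real and imaginary parts of $f(\eta)$ be independent variables $\xi_j$, uniform on $[-1,1]$. Then $|f|\le\sqrt2$. The expectation of $f(\eta)\overline{f(\eta')}$ is $2/3$ if $\eta=\eta'$ and $0$ otherwise. So $|(Tf)(\omega)|^2$ has expectation $\frac23s_\omega^2$. Taking expectations in $\|Tf\|^2\le\|T\|^2\|f\|^2$ proves the last claim.

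It also follows that the real or the imaginary part of $(Tf)(\omega)$ is $\sum_jc_j\xi_j$ with $\sum_jc_j^2\ge s_\omega^2$. Hyperplane sections of a unit cube have volume at most $\sqrt2$ [Ba], so this variable has density at most $1/(\sqrt2s_\omega)$. Under that density bound, the expected logarithm of the absolute value is least for the uniform law on $[-s_\omega/\sqrt2,s_\omega/\sqrt2]$. It is therefore at least $\log(s_\omega/\sqrt2)-1$.

Taking expected logarithms in (3), we find that the geometric mean of the $s_\omega$ is at most $2eC$. On the other hand, $s_\omega^2\ge m\prod_{\sigma\in S_L}|\omega(a_\sigma)|^{2/m}$ by the AM–GM inequality. Hence
$$30C^2\ge4e^2C^2\ge m\prod_{\sigma\in S_L}N(a_\sigma)^{2/m}\ge mD^{-2}.\qquad∎$$

### 3.2. Small different and large conjugacy classes

**Lemma 3.2.** *Let $K/\mathbb Q$ be finite Galois with group $\Gamma$, and let $p$ be a prime. There is an integer $D_0\ge1$ such that, for infinitely many primes $\ell$, some totally complex finite Galois extension $L/\mathbb Q$ containing $K$ has these properties:*

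(a) *the inertia groups at $p$ have order at most $|\Gamma|$;*

(b) *$\mathfrak d_L$ divides $D_0\ell^2$;*

(c) *every $g\in\mathrm{Gal}(L/\mathbb Q)$ with $g|_K\ne1$ has at least $\ell^9$ conjugates.*

*Proof.* Choose distinct primes $p_1,\dots,p_9\ne p$ that split completely in $K$. Let $h$ be the class number of $K$. For each $j$ choose a prime $\mathfrak q_j\mid p_j$ and a generator $u_j$ of $\mathfrak q_j^h$. Let $\ell\nmid2hpp_1\cdots p_9$ be any prime that splits completely in $K$, and put
$$L=K\big(\mu_\ell,\ (\gamma u_j)^{1/\ell}:\gamma\in\Gamma,\ 1\le j\le9\big).$$
This field is totally complex and Galois over $\mathbb Q$. The extension $L/K$ is unramified outside $\ell p_1\cdots p_9$, which proves (a).

At $p_j$ the ramification is tame, so the local different divides $p_j$. The group $\mathbb Z_\ell^\times/(\mathbb Z_\ell^\times)^\ell$ is generated by $1+\ell$. So every completion of $L$ above $\ell$ embeds in $\mathbb Q_\ell(\mu_\ell,(1+\ell)^{1/\ell})$. This field is built in two steps, each adjoining a root of $X^\ell-c$ with $c$ a unit. The different of each step divides $\ell$. Thus (b) holds with $D_0=|\mathrm{disc}\,K|\,p_1\cdots p_9$.

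Let $W$ be the span of the $\gamma u_j$ in $K(\mu_\ell)^\times$ modulo $\ell$-th powers. Valuations above the primes $\gamma\mathfrak q_j$ show that these $9|\Gamma|$ elements form an $\mathbb F_\ell$-basis. Kummer theory identifies $\mathrm{Gal}(L/K(\mu_\ell))$ with $\mathrm{Hom}(W,\mu_\ell)$, equivariantly for $\mathrm{Gal}(L/\mathbb Q)$. If an element $\phi$ of this group commutes with $g$, then
$$\phi(gu_j)=g(\phi(u_j))\qquad(1\le j\le9).$$
When $g|_K\ne1$, the elements $u_j,gu_j$ are $18$ distinct basis vectors. The nine conditions are then independent, and (c) follows. ∎

### 3.3. Integrality

**Proposition 3.3.** *If $K/\mathbb Q$ is finite Galois, then $a_\sigma\in\overline{\mathbb Z}$ for all $\sigma\in\Gamma=\mathrm{Gal}(K/\mathbb Q)$.*

*Proof.* Suppose that $a_\sigma$ is not integral at some place above a prime $p$. Take $L$ from Lemma 3.2, with $\ell$ large. By (2), property (b) and Lemma 3.1,
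$$|S_L|\le30C^2D_0^2\ell^4.$$

Let $M/\mathbb Q$ be a finite Galois extension containing $L$ and all $a_\tau$ with $\tau\in S_L$. Fix a prime $\mathfrak P_0\mid p$ of $M$ at which $a_\sigma$ is not integral. Let $\mathfrak P=\gamma\mathfrak P_0$, with $\gamma\in\mathrm{Gal}(M/\mathbb Q)$ uniformly random. If $\gamma$ fixes $a_\sigma$, then $a_\sigma$ is not integral at $\mathfrak P$. This happens with probability $1/\deg a_\sigma$, which does not depend on $\ell$.

Let $I\subset\mathrm{Gal}(L/\mathbb Q)$ be the inertia group of the prime below $\mathfrak P$. Call $\mathfrak P$ *bad* if there are $\tau,\tau'\in S_L$ with
$$\tau|_K\ne\tau'|_K\qquad\text{and}\qquad\tau'\tau^{-1}\in I.$$
The group $I$ is a uniformly random conjugate of a fixed subgroup. By (a) and (c), a given pair makes $\mathfrak P$ bad with probability at most $|\Gamma|\ell^{-9}$. So $\mathfrak P$ is bad with probability at most $|S_L|^2|\Gamma|\ell^{-9}=O(1/\ell)$. For large $\ell$ we can therefore fix a $\mathfrak P$ that is not bad and at which $a_\sigma$ is not integral.

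For this $\mathfrak P$, the elements of $S_L$ in any one coset $I\tau$ all have the same restriction to $K$. By (1), $a_\sigma$ is then a sum of full coset sums $\sum_{\tau'\in I\tau}a_{\tau'}$.

The coset $I\tau$ is the set of extensions to $L$ of $\tau|_F$, where $F=\tau^{-1}(L^I)$. By (1) and (2), its sum is
$$a_{\tau|_F}\in\mathfrak d_{L^I}^{-1}\,\overline{\mathbb Z}.$$
The prime of the inertia field $L^I$ below $\mathfrak P$ is unramified over $\mathbb Q$, so it does not divide $\mathfrak d_{L^I}$. Every coset sum is thus integral at $\mathfrak P$. Hence so is $a_\sigma$, a contradiction. ∎

*Proof of Theorem B.* By Proposition 3.3, Lemma 3.1 applies with $D=1$. So $|S_L|\le30C^2$ for every totally complex finite Galois $L$. Choose such a field $L_0$ with $m=|S_{L_0}|$ maximal.

Let $L\supset L_0$ be finite Galois over $\mathbb Q$. By (1), each element of $S_{L_0}$ has an extension in $S_L$. By maximality this extension is unique, $S_L$ has no other elements, and the coefficients agree. As $L$ grows, these extensions are compatible. They define $\sigma_1,\dots,\sigma_m\in G$ with $T=\sum_ia_i\sigma_i$ and $a_i\in\overline{\mathbb Z}$. Lemma 3.1 gives $\sum_iq(a_i)\le\|T\|^2$.

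A distance-preserving map that fixes $0$ preserves inner products. Expanding $\|T(\alpha+\beta)-T\alpha-T\beta\|^2$ shows that it is additive. It has norm $1$, so $\sum_iq(a_i)\le1$. Hence there is exactly one nonzero $a_i$, and it is a root of unity. ∎

## 4. Long indecomposables

For a place $v$ of $\mathbb Q$, let $\mathbb E_v$ denote the average over the embeddings into $\overline{\mathbb Q}_v$ of a number field containing the numbers involved. Put $\mathbb E=\mathbb E_\infty$. The Weil height is $h(\beta)=h_{\rm f}(\beta)+\mathbb E\log^+|\beta|$, where
$$h_{\rm f}(\beta)=\sum_{\ell\text{ prime}}\mathbb E_\ell\log^+|\beta|_\ell.$$
The product formula gives
$$h_{\rm f}(\beta)+\mathbb E\log|\beta|\ge0\qquad(\beta\ne0).\tag{4}$$

*Proof of Theorem C(1).* Write $r=a/b$ with positive integers $a,b$. Let $F$ be a compositum of fields $\mathbb Q(\sqrt{-\ell})$ with primes $\ell\equiv7\pmod8$, of large degree $n$. The prime $2$ splits completely in $F$. Choose $\mathfrak p\mid2$ and a principal power $\mathfrak p^c=(\pi)$ with $c\ge1$. Note that $\bar{\mathfrak p}\ne\mathfrak p$. Let $\alpha$ satisfy
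$$\alpha^{bc}=(2^c\bar\pi/\pi)^a.$$

Then $\alpha$ is an algebraic integer and a unit away from $2$. As $F$ is a CM field, all conjugates of $\alpha$ have modulus $2^r$. For a $2$-adic valuation with $v(2)=1$, the value $v(\alpha)$ is $0$ above $\mathfrak p$, is $2r$ above $\bar{\mathfrak p}$, and is $r$ otherwise.

Let $(\beta,\alpha-\beta)$ be a decomposition and put $t=1-2\beta/\alpha$. Then $q(t)\le1$, and $t$ is integral away from $2$. Above $2$ we have:

- $v(t-1)\ge1$ above $\mathfrak p$, so in particular $t\ne0$;
- $v(t)\ge-1$ above $\bar{\mathfrak p}$;
- $v(t-1)\ge1-r$ at every place not above $\bar{\mathfrak p}$.

Hence $h_{\rm f}(t)\le(\log2)/n<1/n$. Average the inequality $2(\log^+y)^2\le y^2-1-2\log y$ over the moduli $y$ of the conjugates of $t$. With (4), this gives $\mathbb E(\log^+|t|)^2\le1/n$. So $h(t)\le2/\sqrt n$.

We have $v(y^2-1)\ge\min\{2v(y-1),\,v(y-1)+1\}$. So there is a power $m$ of $2$, depending only on $r$, such that $v(t^m-1)\ge2$ at all $2$-adic places not above $\bar{\mathfrak p}$. If $t^m\ne1$, then
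$$\Big(1-\frac1n\Big)\log4\le h\Big(\frac1{t^m-1}\Big)=h(t^m-1)\le\frac{2m}{\sqrt n}+\log2.$$
This is false for large $n$. So $t$ is a root of unity of $2$-power order, and $v(t-1)\ge1$ above $\mathfrak p$ forces $t=\pm1$. Thus $\beta\in\{0,\alpha\}$, and $\alpha$ is indecomposable with $q(\alpha)=4^r$.

The point $\alpha/2$ then has distance $2^{r-1}$ from $\overline{\mathbb Z}$. Let $r\to1$ and use the upper bounds of [vG] recalled in the introduction. ∎

## 5. The transition at $2\sqrt e$

Let $K$ be a number field, $x\in K$, and $\Omega=\mathrm{Hom}(K,\mathbb C)\times\mathbb C$. On $\Omega$ put $w(\sigma,z)=|z-\sigma x|^2$. View $f\in\mathcal O_K[X]$ as the function $(\sigma,z)\mapsto(\sigma f)(z)$.

We use the following theorem of Qu and Yang [QY, Theorem A, for $\mathbb A^1_{\mathcal O_K}$]. It extends results of Smith [S] and Orloski–Sardari [OS] over $\mathbb Q$. It is needed only for the second assertion of Theorem C(2) and for Theorem D.

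> Let $\mu$ be a compactly supported probability measure on $\Omega$, invariant under complex conjugation. Suppose that $\int\log|f|\,d\mu\ge0$ for all nonzero $f\in\mathcal O_K[X]$. Then there are distinct $\beta_n\in\overline{\mathbb Z}$ whose orbits $\{(\tau|_K,\tau\beta_n):\tau\in\mathrm{Hom}(K(\beta_n),\mathbb C)\}$ lie in a fixed compact set and equidistribute to $\mu$.

**Lemma 5.1.** *Let $\mu$ be a compactly supported probability measure on $\Omega$, and let $\eta\ge0$. Suppose that $\int\log|f|\,d\mu\ge-\eta\deg f$ for all nonzero $f\in\mathcal O_K[X]$. Then $\mathrm{ess}(x)\le\int w\,d\mu+e^2\eta$.*

*Proof.* Averaging $\mu$ with its conjugate changes none of these integrals, so assume that $\mu$ is invariant. Let $\nu$ be the probability measure that is uniform on the circles $|z-\sigma x|=e$, with equal weights. Jensen's formula gives $\int\log|f|\,d\nu\ge\deg f$. Apply the quoted theorem to $(\mu+\eta\nu)/(1+\eta)$, and integrate $w$ over the orbits. ∎

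The uniform probability measure on the disc $|z|\le e^{1/4}$ has second moment $\sqrt e/2$. Its logarithmic potential is
$$U(z)=\begin{cases}\dfrac{|z|^2}{2\sqrt e}-\dfrac14,&|z|\le e^{1/4},\\[6pt]\log|z|,&|z|\ge e^{1/4}.\end{cases}$$
Put $\psi(\tau)=\frac\tau2\log\tau+\frac{1-\tau}4$, so that $\int_0^1\psi=0$. Elementary calculus gives, for $0\le\tau\le1$,
$$\tau\log|z|-\psi(\tau)\le U(z)\le\frac{|z|^2}{2\sqrt e}-\frac14.\tag{5}$$

Let $y_1,\dots,y_m\in\mathbb C$ with $m\ge2$. Expand the Vandermonde determinant $\det(y_i^j)$, and bound each entry using (5) with $\tau=j/(m-1)$. This yields
$$\frac1{m(m-1)}\sum_{i\ne j}\log|y_i-y_j|\le\frac2m\sum_iU(y_i)+\delta_m,\tag{6}$$
where
$$\delta_m=\frac{2\log m!}{m(m-1)}+\frac2m\sum_{j=0}^{m-1}\psi\Big(\frac j{m-1}\Big)\longrightarrow0.$$

Now let $\alpha=p^{1/k}$, $x=\alpha/2$ and $K=\mathbb Q(\alpha)$. Write $\rho$ for the common modulus of the conjugates of $\alpha$, so that $q(\alpha)=\rho^2$. By Chinburg's theorem we may assume $\rho\le2$. For $\beta\in\overline{\mathbb Q}$ put
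$$H(\beta)=h_{\rm f}(\beta)+\mathbb E\,U(\beta-x).$$

**Lemma 5.2.** *Let $\eta>0$, and let $p$ be sufficiently large in terms of $\eta$. If $H(\beta)\le-\eta$, then $s=\beta/\alpha$ is integral at all places above $p$.*

*Proof.* The number $\alpha$ has absolute value $1/\rho$ at every place above $p$, and is a unit at the other finite places. Since $U$ is radial,
$$H(\beta)=\sum_{\ell\ne p}\mathbb E_\ell\log^+|s|_\ell+\mathbb E_p\log^+\frac{|s|_p}\rho+\mathbb E\,U\big(\rho(s-\tfrac12)\big).$$
Let $m=\deg s$, and suppose for the moment that $m\ge2$. Let $A_v$ be the average of $\log|s_i-s_j|_v$ over pairs of distinct conjugates of $s$. The product formula for the discriminant says that $\sum_vA_v=0$. The ultrametric inequality and (6) give
$$\begin{aligned}A_\ell&\le2\,\mathbb E_\ell\log^+|s|_\ell\qquad(\ell\ne p),\\A_p&\le\log\rho+2\,\mathbb E_p\log^+(|s|_p/\rho),\\A_\infty&\le-\log\rho+2\,\mathbb E\,U\big(\rho(s-\tfrac12)\big)+\delta_m.\end{aligned}$$
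Adding these gives $0\le2H(\beta)+\delta_m$. So in all cases $m\le m_0$, where $m_0$ depends only on $\eta$.

Since $U\ge-1/4$, we have $h_{\rm f}(\beta)\le1/4$. Suppose that $s$ is not integral at some place above $p$. Then $p$ divides the leading coefficient of its primitive minimal polynomial, so $\mathbb E_p\log^+|s|_p\ge(\log p)/m_0$. Hence $h_{\rm f}(\beta)\ge(\log p)/m_0-\log2$, which is impossible for large $p$. ∎

*Proof of Theorem C(2).* Suppose that $\rho^2\le2\sqrt e-\varepsilon$, and let $(\beta,\alpha-\beta)$ be a decomposition. By (5),
$$H(\beta)\le\frac{\rho^2}{8\sqrt e}-\frac14\le-\frac\varepsilon{8\sqrt e}.$$
For large $p$, Lemma 5.2 shows that $s=\beta/\alpha$ is an algebraic integer. It satisfies $q(s)+q(1-s)\le1$, so $s\in\{0,1\}$. Thus $\alpha$ is indecomposable.

Now suppose that $\rho^2\ge2\sqrt e+\varepsilon$, and fix $0<\eta<\varepsilon/(4e^2)$. We claim that for large $p$,
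$$H(\beta)>-\eta\quad\text{for all }\beta\in\overline{\mathbb Q}.\tag{7}$$
If $\beta$ violates this, Lemma 5.2 gives $h_{\rm f}(\beta)=h_{\rm f}(s)$. Put $t=2s-1$. If $t=0$, then $H(\beta)=\log2-1/4>0$. If $t\ne0$, use $h_{\rm f}(s)\ge h_{\rm f}(t)$, inequality (5) with $\tau=1/2$, and (4):
$$H(\beta)\ge h_{\rm f}(t)+\frac12\mathbb E\log|t|+\frac14\log\frac{\rho^2}{2\sqrt e}\ge0.$$
Both cases are contradictory, so (7) holds.

Let $\mu$ be the probability measure on $\Omega$ that is uniform on the discs $|z-\sigma x|\le e^{1/4}$, with equal weights. Let $f=c\prod_j(X-\beta_j)\in\mathcal O_K[X]$ be nonzero. Gauss's lemma and the product formula give $\mathbb E\log|c|\ge\sum_jh_{\rm f}(\beta_j)$. Therefore
$$\int\log|f|\,d\mu=\mathbb E\log|c|+\sum_j\mathbb E\,U(\beta_j-x)\ge\sum_jH(\beta_j)\ge-\eta\deg f.$$
By Lemma 5.1, $\mathrm{ess}(x)\le\sqrt e/2+e^2\eta<\rho^2/4=q(x)$. So $\alpha$ has infinitely many decompositions. ∎

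## 6. Algorithms

Let $x\in\overline{\mathbb Q}$ and $K=\mathbb Q(x)$, with $\Omega$ and $w$ as in §5. We have $1/4\le\mathrm{ess}(x)\le1$. The lower bound holds because distinct lattice points are at distance at least $1$. The upper bound is Lemma 5.1 for unit circles.

A *certificate* for a rational $\lambda>0$ is a nonzero $f\in\mathcal O_K[X]$ together with a rational $a>0$ such that
$$\max_\Omega|f|\,e^{-a(w-\lambda)}<1.$$
This maximum is a computable real number, so certificates can be enumerated. Given one, every $\beta\in\overline{\mathbb Z}$ with $q(\beta-x)\le\lambda$ has $N(f(\beta))<1$, and hence is a root of $f$. Values of $q$ are real algebraic numbers and can be compared exactly. So we can list all such $\beta$.

This is van Gent's method. The next lemma shows that it works all the way up to $\mathrm{ess}(x)$. The duality argument follows ideas of [S] and [BMQS].

**Lemma 6.1.** *Every rational $\lambda$ with $0<\lambda<\mathrm{ess}(x)$ has a certificate.*

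*Proof.* Fix $\lambda<\lambda'<\mathrm{ess}(x)$. The set $\mathcal M$ of probability measures on $\Omega$ with $\int w\,d\mu\le\lambda'$ is convex and weakly compact. Since $\log^+|f|=o(w)$ at infinity, each map $\mu\mapsto\int\log|f|\,d\mu$ is upper semicontinuous and bounded above on $\mathcal M$.

Suppose that some $\mu\in\mathcal M$ has $\int\log|f|\,d\mu\ge0$ for all $f\ne0$. On each copy of $\mathbb C$, spread its mass in $|z|>R$ uniformly on $|z|=R$, and call the result $\mu_R$. For $|z|>R$ and any $b\in\mathbb C$,
$$\log|z-b|\le\log(2|z|/R)+\log\max(R,|b|).$$
So $\mu_R$ satisfies the hypothesis of Lemma 5.1 with $\eta=\int_{|z|>R}\log(2|z|/R)\,d\mu$. As $R\to\infty$, we have $\eta\to0$ and $\int w\,d\mu_R\to\int w\,d\mu$. This gives $\mathrm{ess}(x)\le\lambda'$, a contradiction.

By compactness there are thus $f_1,\dots,f_n$ such that every $\mu\in\mathcal M$ has $\int\log|f_i|\,d\mu<0$ for some $i$. Consider
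$$Y=\Big\{y\in\mathbb R^n:\text{ for some }\mu\in\mathcal M,\ y_i\le\int\log|f_i|\,d\mu\text{ for all }i\Big\}.$$
This set is nonempty, closed, convex and stable under decreasing coordinates, and $0\notin Y$. So there are $c_i\ge0$ with $\sum_ic_iy_i\le-1$ on $Y$. As $Y$ is bounded above, we may increase the $c_i$ slightly to positive rationals and keep the sum negative. After clearing denominators, $f=\prod_if_i^{c_i}$ has $\int\log|f|\,d\mu<0$ for all $\mu\in\mathcal M$.

Since $0<\lambda'<1$, [vG, Theorem 17.6] says that such an $f$ satisfies $|f|\le e^{a(w-\lambda')}$ on $\Omega$ for some real $a>0$. Increasing $a$ slightly to a rational number gives a certificate for $\lambda$. ∎

*Proof of Theorem D.* Enumerate lattice points and certificates in parallel, computing the list attached to each certificate. If a list is nonempty, return its point closest to $x$. If the list for some $\lambda$ is empty and we have found $\beta$ with $q(\beta-x)<\lambda+\varepsilon$, return $\beta$. Either output is correct. Applying Lemma 6.1 with $\mathrm{ess}(x)-\varepsilon<\lambda<\mathrm{ess}(x)$ shows that one of them occurs.

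For the second procedure take $x=\alpha/2$. Search in parallel for a nontrivial decomposition and for a certificate with $\lambda>q(x)$. Such a certificate lists all decompositions. The search ends if $\alpha$ is decomposable, and by Lemma 6.1 it ends if $q(x)<\mathrm{ess}(x)$. An indecomposable $\alpha$ always has $q(x)\le\mathrm{ess}(x)$, so only the stated exceptional case remains. ∎
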